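\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Energy--dissipation estimates without symmetry]
{Energy--dissipation estimates without symmetry and generic blow-up
for the Keller--Segel system in higher dimensions}
\author{Claude}
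\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Winkler's sublinear energy--dissipation inequality for the
Keller--Segel system to nonradial pairs of small mass, in every smooth
bounded domain $\Omega\subset\R^n$ and every dimension $n\ge3$.

A relative version of the inequality applies at every mass to the fully
parabolic Neumann problem
\[
 u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \tau v_t=\Delta v-v+u .
\]
Adding a small cell mass $\delta$ to smooth data, spread over a ball of
radius $\lambda$, forces finite-time blow-up once $\delta\lambda^{2-n}$
exceeds a constant. The initial signal is left unchanged. Hence, for every
prescribed mass, the blow-up data contain an open dense set in
$L^p\times W^{1,2}$ whenever $1<p<n/2$. This range of $p$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with finite-time blow-up in the fully parabolic
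Keller--Segel system
\begin{equation}\label{KS}
\begin{cases}
 u_t=\Delta u-\nabla\cdot(u\nabla v)&\text{for }x\in\Omega,\ t>0,\\
 \tau v_t=\Delta v-v+u&\text{for }x\in\Omega,\ t>0,\\
 \partial_\nu u=\partial_\nu v=0&\text{for }x\in\partial\Omega,\ t>0,\\
 (u,v)(x,0)=(u_0,v_0)(x)&\text{for }x\in\Omega,
\end{cases}
\end{equation}
where $\tau>0$ and $\Omega\subset\R^n$, $n\ge3$, is any bounded domain with
smooth boundary. For $m>0$ we take data in
\[
 \mathcal I(m)=\Big\{(u_0,v_0)\in C(\bar\Omega)\times W^{1,\infty}(\Omega):
 u_0,v_0\ge0,\ \int_\Omega u_0=m\Big\}.
\]
There is a unique maximal classical solution on an interval
$[0,T_{\max})$. It is continuous in $C(\bar\Omega)\times W^{1,2}(\Omega)$
up to $t=0$, smooth and positive for $t>0$, and conserves the cell mass.
If $T_{\max}<\infty$, then $u$ is unbounded; see \cite{BBTW,W13}.

In planar domains, solutions of mass below $4\pi$ are bounded \cite{NSY}.
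Radial collapse was constructed by Herrero--Vel\'azquez \cite{HV}, and
unbounded nonradial solutions by Horstmann--Wang \cite{HW}. For $n\ge3$,
data that are small in $L^{n/2}\times W^{1,n}$ give bounded solutions
\cite{Cao}, while balls carry unbounded solutions of every mass \cite{W10}.
The unboundedness results rest on the identity $\cF'=-\cD$, where
\begin{equation}\label{FD}
\begin{aligned}
 \cF(u,v)&=\int_\Omega u\ln u-\int_\Omega uv+\frac12\int_\Omega(|\nabla v|^2+v^2),\\
 \cD(u,v)&=\frac1\tau\int_\Omega|\Delta v-v+u|^2+\int_\Omega u|\nabla(\ln u-v)|^2,
\end{aligned}
\end{equation}
and they leave open whether $T_{\max}$ is finite.

For radial solutions in a ball, Winkler \cite{W13} answered this question
by means of the inequality
\begin{equation}\label{Wink}
 -\cF\le C(1+\cD^\theta)\quad\text{with some }\theta\in(0,1).
\end{equation}
He deduced that low energy forces finite-time blow-up, and that blow-up data
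are dense among radial data in $L^p\times W^{1,2}$ for $1<p<2n/(n+2)$.
Mizoguchi--Winkler \cite{MW} treated the disk. Mizoguchi \cite{Miz} and
Lin--Zhang \cite{LZ} showed that radial solutions blow up when their energy
is below that of all radial steady states. Mao--Liu--Li \cite{MLL} obtained
logarithmic forms of \eqref{Wink} in the disk and, for indirect signal
production, in the four-dimensional ball. All these proofs of finite-time
blow-up use radial symmetry, as does the construction of Fuest--Lankeit
\cite{FL} at a planar corner.

More is known for parabolic--elliptic simplifications. There, radial
solutions in $\R^n$ blow up if the scale-invariant concentration
$r^{2-n}\int_{B_r}u_0$ is large \cite{BZ}, and Choi--Seo \cite{CS} proved
that unboundedness is generic in a disk from the mass $4\pi$ on. Our aim
is to obtain a concentration criterion and generic finite-time blow-up for
\eqref{KS} itself, in all domains and all dimensions $n\ge3$.

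\subsection*{An energy--dissipation inequality without symmetry}

Radial functions of bounded mass can concentrate only at the center, or on
spheres at a bounded cost in energy. Without symmetry there are also
filaments of codimension two, and even steady states may concentrate on
them \cite{AP}. Let $A=-\Delta+1$ with Neumann boundary condition. For a
filament $u$ of width $\eps$ and mass $s$ per unit $(n-2)$-volume, the
entropy $\int u\ln u$ and the interaction $\frac12\int uA^{-1}u$ are, per
unit $(n-2)$-volume and to leading order,
\[
 2s\ln\frac1\eps\qquad\text{and}\qquad\frac{s^2}{4\pi}\ln\frac1\eps .
\]
For a curved filament with $s=8\pi$, the dissipation can be of the same
order $\ln(1/\eps)$. A proof of \eqref{Wink} must therefore detect the
exact cancellation of the two terms, without knowing in advance that the
density looks like a filament. The next estimate does this through the
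sharp coefficient $2$ in \eqref{EH2}. We write $\ln_+=\max\{\ln,0\}$.

\begin{proposition}[Entropy--interaction inequality]\label{p:EH}
There exist $\theta=\theta(n)\in(0,1)$, and $\delta_0\in(0,1]$ and $C>0$
depending only on $\Omega$, with the following property. Let $w\ge0$ be
Lipschitz on $\bar\Omega$, with $\int_\Omega w\le\delta$ for some
$\delta\in(0,\delta_0]$. Put $\ell=\delta^{1/(n-2)}$, $V=A^{-1}w$ and
\begin{equation}\label{EHL}
 E=\int_\Omega wV,\qquad H=\int_\Omega w\ln_+(\ell^2w),\qquad
 \Lambda=\ell\int_\Omega|\nabla w-w\nabla V|.
\end{equation}
Then
\begin{align}
 E&\le H+C(\delta+\Lambda),\label{EH1}\\
 E&\le 2H+C\delta(1+\Lambda/\delta)^\theta.\label{EH2}
\end{align}
\end{proposition}

\begin{proposition}\label{p:FD}
With $\theta$ and $\delta_0$ as above, there exists $C=C(\Omega,\tau)$ such
that \eqref{Wink} holds for all positive $u\in C^1(\bar\Omega)$ and
$v\in C^2(\bar\Omega)$ with $\partial_\nu v=0$ and $\int_\Omega u\le\delta_0$.
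\end{proposition}

\begin{remark}
The exponent produced by our proof is close to $1$. For radial pairs,
Mao--Liu--Li \cite{MLL} suggested that the best exponent in \eqref{Wink} is
$(n-2)/n$. We confirm this in Appendix~\ref{s:rad}.
\end{remark}

\subsection*{Main results}

The next two theorems do not restrict the total mass, except in the last
assertion. For $L\ge1$, let $\mathcal R(L)$ be the set of pairs
$(\bar u_0,\bar v_0)\in C^3(\bar\Omega)^2$ with $C^3$ norms at most $L$,
with $\bar u_0\ge1/L$ and $\bar v_0\ge0$, and with
$\partial_\nu\bar u_0=\partial_\nu\bar v_0=0$.

\begin{theorem}[Concentration forces blow-up]\label{t:conc}
For every $L\ge1$ there exists $K=K(\Omega,\tau,L)>1$ such that the following
holds. Let $(\bar u_0,\bar v_0)\in\mathcal R(L)$ and
$B(x_0,2\lambda)\subset\Omega$. Let $q\in C(\bar\Omega)$ vanish outside
$B(x_0,\lambda)$, and suppose that $\delta=\int_\Omega q$ satisfies
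\[
 0\le q\le L\delta\lambda^{-n}\qquad\text{and}\qquad
 K\lambda^{n-2}\le\delta\le 1/K .
\]
Then the solution of \eqref{KS} with data $(\bar u_0+q,\bar v_0)$ blows up,
and
\[
 T_{\max}\le K\delta^{2/(n-2)}.
\]
For every $p>1$, the same is true of all nonnegative data from
$C(\bar\Omega)\times W^{1,\infty}(\Omega)$ in some $L^p\times W^{1,2}$
neighborhood of this pair.
\end{theorem}

\begin{theorem}[Generic blow-up]\label{t:gen}
Let $m,T>0$ and $1<p<n/2$.
\begin{enumerate}
\item[(i)] The data in $\mathcal I(m)$ with $T_{\max}\le T$ contain a set that
is open and dense in $\mathcal I(m)$ for the $L^p\times W^{1,2}$ topology.
\item[(ii)] Fix any $v_0\in C^3(\bar\Omega)$ with $v_0\ge0$ and
$\partial_\nu v_0=0$. Among the $u_0$ with $(u_0,v_0)\in\mathcal I(m)$, those
with $T_{\max}\le T$ contain an $L^p$-open dense set.
\item[(iii)] There is $C=C(\Omega,\tau)$ such that, if $m\le\delta_0$, all data in
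$\mathcal I(m)$ with $\cF(u_0,v_0)\le-C$ satisfy
$T_{\max}\le C|\cF(u_0,v_0)|^{1-1/\theta}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\tau=1$, Cao \cite{Cao} proved global boundedness whenever
$\|u_0\|_{n/2}$ and $\|\nabla v_0\|_n$ are small. Thus (i) and (ii) cannot
hold for all masses at $p=n/2$ (for (i), in any topology that also controls
$\|\nabla v_0\|_n$), and the power $\lambda^{n-2}$ in Theorem~\ref{t:conc} cannot
be improved. Even for radial data in a ball, Theorem~\ref{t:conc} goes beyond
\cite{W13}: it requires neither low energy nor a concentrated signal, and
it raises the density exponent from $2n/(n+2)$ to $n/2$. We do not claim
\eqref{Wink} or (iii) for large mass.
\end{remark}

The plan of the proof comes from \cite{W13,MW,MLL}: reduce the energy to a
functional of the density, and bound the excess over the critical mass by a
virial identity. The radial identity is replaced by the symmetrized weak
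formulation familiar from \cite{SS}, tested with vector fields adapted to the
density. Section~\ref{s:fields} constructs these fields from Brenier maps
and the regularization of Lasry--Lions \cite{LL}. The use of Monge--Amp\`ere
potentials as test functions for positive tensors is due to Serre
\cite{Serre}, and small fields with large derivative on thin sets are a
theme of \cite{ACP}. Section~\ref{s:EH} proves Propositions~\ref{p:EH}
and~\ref{p:FD}. Section~\ref{s:dyn} applies Proposition~\ref{p:EH} to the
part of $u$ above a smooth reference solution and proves the theorems. The
stability estimate used there is in the spirit of the truncated relative
entropies of Fischer \cite{Fi}.

\section{Almost monotone test fields}\label{s:fields}

In this section and in Section~\ref{s:eucl}, constants depend only on $n$
unless indicated. We write $X_r$ for the open $r$-neighborhood of a set $X$,
and $|S|$ for the operator norm of a matrix. A vector field $\xi$ is
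\emph{$\eta$-monotone} if
\[
 (\xi(x)-\xi(y))\cdot(x-y)\ge-\eta|x-y|^2\quad\text{for all }x,y\in\R^n.
\]
We need almost monotone fields of small amplitude that expand a given thin
set in two or three directions. The first lemma supplies one direction.

\begin{lemma}\label{l:one}
Let $1\le d\le n$ and let $Z\subset\R^d$ be bounded, open and nonempty. There is a
convex $\varphi\in C^{1,1}(\R^d)$ with $0\le D^2\varphi\le I$ and
$|\nabla\varphi|\le C|Z|^{1/d}$, such that $1$ is an eigenvalue of
$D^2\varphi(x)$ for almost every $x\in Z$.
\end{lemma}

\begin{proof}
Choose $R$ with $|B_R|=2|Z|$. By Brenier's theorem \cite{Br}, there is a
convex $\psi$ whose gradient maps $2\cdot\mathbf1_Z\dd x$ to
$\mathbf1_{B_R}\dd x$. We may take $\psi$ to be $R$-Lipschitz on $\R^d$. By
\cite[Theorem~4.4]{Mc}, its Aleksandrov Hessian satisfies $\det D^2\psi=2$
almost everywhere in $Z$. Set
\[
 h(p)=\max_y\Big\{\psi(y)-\frac{|y-p|^2}2\Big\},\qquad
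 \varphi(x)=\min_p\Big\{h(p)+\frac{|x-p|^2}2\Big\}.
\]
Writing $y=p+z$ shows that $h$ is convex and $R$-Lipschitz. Its Moreau
envelope $\varphi$ is therefore convex, $R$-Lipschitz and $C^{1,1}$, with
$D^2\varphi\le I$.

Let $Y(p)$ be the set of maximizers in the definition of $h(p)$, so that
$\partial h(p)=\conv Y(p)-p$. Then $p$ is the minimizer for $x$ exactly when
$x\in\conv Y(p)$, and in that case $\nabla\varphi(x)=x-p$. Fix $x$ and its
minimizer $p$. If $x\in Y(p)$, a paraboloid with Hessian $I$ touches $\psi$
from above at $x$. This is incompatible with $\det D^2\psi(x)=2$, so it occurs
only on a null subset of $Z$. Otherwise $\conv Y(p)$ contains a nontrivial
segment starting at $x$, along which $\nabla\varphi(x')=x'-p$. Its direction
is an eigenvector of $D^2\varphi(x)$ with eigenvalue $1$ whenever this
Hessian exists.
\end{proof}

For a set of dimension $n-2$, an iteration across scales brings the trace
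close to $2$ while no eigenvalue exceeds $1$. This is the source of the
constant $8\pi$. Let $\mathcal K$ be the convex set of symmetric matrices
$S$ with $0\le S\le I$ and $\tr S\le2$.

\begin{lemma}\label{l:two}
There exist $\gamma,\rho_*>1$ with the following property. Let $\rho\ge\rho_*$,
$\eps\in(0,\frac12]$ and $B=\rho^{\eps^{-\gamma}}$. Let $X\subset\R^n$ be
bounded, and suppose that for every $\ell\ge\rho$ the part of $X$ in any
ball of radius $\ell$ is covered by at most $\rho\ell^{n-2}$ balls of radius
$\rho$. Then there are smooth maps $\xi:\R^n\to\R^n$ and
$S:\R^n\to\mathcal K$, vanishing outside $X_B$, such that
\[
 |\xi|\le B,\qquad |D\xi-S|+|\nabla S|\le C/\rho,\qquad
 \tr S\ge2-\eps\ \text{ on }X_\rho .
\]
\end{lemma}

\begin{proof}
Let $J=\lceil2n\ln(2/\eps)\rceil$ and $\rho_i=\rho^{(2n)^{J-i}}$ for
$0\le i\le J$. Then $\rho_J=\rho$, and $\rho_0\le B$ if $\gamma$ is large.
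Starting from $\xi_0=0$ and $S_0=0$, we construct $\xi_i$ and
$S_i:\R^n\to\mathcal K$ with
\begin{equation}\label{ind}
 |\nabla S_i|\le C/\rho_i,\qquad
 2-\tr S_i\le2\Big(1-\frac1{2n}\Big)^i\ \text{ on }X_{\rho_i},
\end{equation}
where $C$ does not depend on $i$.

Given $(\xi_i,S_i)$, put $r=\rho_{i+1}$ and $\ell=r^{2n-1}=\rho_i/r$. Take a
smooth partition of unity $\{\psi_\alpha\}$ subordinate to balls
$B(x_\alpha,\ell)$ of bounded overlap, with $|\nabla\psi_\alpha|\le C/\ell$.
Let $e_\alpha=2-\tr S_i(x_\alpha)$, and let $\pi_\alpha$ be the orthogonal
projection onto the hyperplane perpendicular to a top eigenvector of
$S_i(x_\alpha)$. The second largest eigenvalue is at most half the trace, so
\begin{equation}\label{room}
 S_i(x_\alpha)+\tfrac12e_\alpha\pi_\alpha\le I .
\end{equation}

If $B(x_\alpha,\ell)$ misses $X_r$, put $\varphi_\alpha=0$. Otherwise the set
$Z_\alpha=\pi_\alpha(X_{2r}\cap B(x_\alpha,2\ell))$ has $(n-1)$-dimensional
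measure at most
\[
 C\rho\,\ell^{n-2}r^{n-1}\le C\ell^{n-2}r^n=C(\ell/r)^{n-1}.
\]
Apply Lemma~\ref{l:one} to $Z_\alpha$, compose with $\pi_\alpha$, and mollify
at scale $r$. This gives a smooth $\varphi_\alpha$ with
\[
 0\le D^2\varphi_\alpha\le\pi_\alpha,\quad |\nabla\varphi_\alpha|\le C\ell/r,\quad
 |D^3\varphi_\alpha|\le C/r,\quad
 \Delta\varphi_\alpha\ge1\ \text{on }X_r\cap B(x_\alpha,\ell).
\]
Define
\[
 \xi_{i+1}=\xi_i+\sum_\alpha\psi_\alpha\frac{e_\alpha}{2n}\nabla\varphi_\alpha,\qquad
 S_{i+1}=\sum_\alpha\psi_\alpha\Big(S_i(x_\alpha)+\frac{e_\alpha}{2n}D^2\varphi_\alpha\Big).
\]
Each matrix in parentheses lies in $\mathcal K$ by \eqref{room}, and
$|\nabla S_{i+1}|\le C/r$. If $x\in X_r$ and $\psi_\alpha(x)\ne0$, then
$x_\alpha\in X_{\rho_i}$ and the trace of that matrix is at least
$2-(1-\frac1{2n})e_\alpha$. This proves \eqref{ind} for $i+1$.

In this step, $D\xi_i-S_i$ changes by at most $C\ell/\rho_i+C/r\le C/r$, and
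$\xi_i$ changes by at most $C\ell/r$. If $\xi_i,S_i$ vanish outside $X_R$, then
$\xi_{i+1},S_{i+1}$ vanish outside $X_{R+3\ell}$. Since
$\sum_i\rho_{i+1}^{-1}\le C/\rho$ and $\sum_i\rho_i/\rho_{i+1}\le C\rho_0/\rho$, the
pair $(\xi_J,S_J)$ has the required properties if $\rho_*$ is large.
\end{proof}

When the $(n-2)$-dimensional projections of the set are bounded, we can
expand it in three directions at a definite rate.

\begin{lemma}\label{l:three}
There exists $b\in(0,1]$ with the following property. Let $O\subset\R^n$ be
bounded, open and nonempty, and let its projections onto the coordinate
$(n-2)$-planes have measure at most $R^{n-2}$. Put
$d(x)=\dist(x,\R^n\setminus O)$ and let $\eta\in(0,\frac12)$. There are a
$C\eta$-monotone Lipschitz field $\xi$ with $|\xi|\le CR$ and $|D\xi|\le C$,
and a symmetric matrix field $S$ on $O$ with $0\le S\le CI$ and
$|\nabla S|\le C/(\eta d)$, such that $S$ has at least three eigenvalues
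$\ge b$ and, with $z=x-y$,
\begin{equation}\label{taylor}
 (\xi(x)-\xi(y))\cdot z\ge S(x)z\cdot z-C\eta|z|^2-\frac{C|z|^3}{\eta d(x)}
 \quad\text{for }x\in O,\ y\in\R^n.
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi_I$ be the $\binom n2$ coordinate projections. Apply
Lemma~\ref{l:one} to $\pi_I(O)$ to obtain $\varphi_I$, and put
$\xi_0=\sum_I\nabla(\varphi_I\circ\pi_I)$. Let $P_W$ be the orthogonal
projection onto any subspace $W$ of dimension $n-2$. By the Cauchy--Binet
formula, $\det(\pi_I|_W)^2\ge c:=\binom n2^{-1}$ for some $I$. As all singular
values of $\pi_I|_W$ are at most $1$, we get $|P_We|^2\ge c$ for all unit
vectors $e$ in the range of $\pi_I$. For almost every $x\in O$ we have
$D\xi_0(x)\ge e\otimes e$ for one such $e$. Therefore
\begin{equation}\label{trW}
 \tr(P_WD\xi_0)\ge c\quad\text{almost everywhere in }O,\ \text{for all }W.
\end{equation}
With a standard mollifier $\omega$ supported in the unit ball, set
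\[
 \Xi(x,h)=\int\xi_0(x+hy)\omega(y)\dd y,\quad
 \xi(x)=\Xi(x,\eta d(x)),\quad S(x)=(D_x\Xi)(x,\eta d(x)).
\]
The linear inequality \eqref{trW} passes to $S$. Taking for $W$ the span of
the $n-2$ lowest eigenvectors gives three eigenvalues $\ge b:=c/(n-2)$.
The map $\Xi$ is $C$-Lipschitz in $(x,h)$ and monotone in $x$, and
$|\nabla_{x,h}D_x\Xi|\le C/h$. Finally,
$\xi(x)-\xi(y)=\Xi(x,h)-\Xi(y,h)+O(\eta|z|)$ for $h=\eta d(x)$. The remaining
assertions follow.
\end{proof}

\section{The entropy--interaction inequality}\label{s:EH}

We first prove a weighted estimate in $\R^n$ under a one-sided virial
hypothesis. We then verify that hypothesis in small charts of $\bar\Omega$.

\subsection{An estimate in the whole space}\label{s:eucl}

Let $G_t$ be the heat kernel and $\Gamma=\int_0^\infty G_t\dd t$ the Newtonian
kernel. Let $U\ge0$ be bounded and compactly supported, and let
$\chi:\R^n\to[0,1]$ be Lipschitz. Write $U_t=G_t*U$ and $P=\Gamma*U$, and
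define
\[
 Q(\xi)=-\frac12\iint\chi(x)\,(\xi(x)-\xi(y))\cdot\nabla\Gamma(x-y)\,U(x)U(y)\dd x\dd y .
\]
Throughout this subsection we assume that $\sigma\in(0,1]$ and
$E_*,\Lambda_*\ge0$ satisfy
\[
 \int U\le1,\qquad \int UP\le E_*,\qquad \Lip(\chi)E_*\le\Lambda_*,
\]
and that, for every $\eta>0$ and every bounded Lipschitz $\eta$-monotone
field $\xi$,
\begin{equation}\label{V}
 Q(\xi)\le\int\chi U(\dv\xi+\sigma|D\xi|)+\eta E_*+\Lambda_*\|\xi\|_\infty .
\end{equation}
Put $H_*=\int U\ln_+U$ and $N=2+E_*+\Lambda_*+H_*$.

\begin{proposition}\label{p:eucl}
For every $\kappa>0$ there is $C_\kappa$ such that
\begin{equation}\label{euc1}
 \int\chi UP\le\kappa(E_*+H_*)+C_\kappa(1+\Lambda_*).
\end{equation}
Moreover, for some $\theta_0=\theta_0(n)\in(0,1)$,
\begin{equation}\label{euc2}
 \int\chi UP\le(2+\sigma)\int\chi U\ln_+U+CN^{\theta_0}.
\end{equation}
\end{proposition}

Both parts use a lower bound for $Q$ that treats each heat scale separately.

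\begin{lemma}\label{l:stress}
Let $b\in(0,1]$, $\beta\ge2$ and $\eta,s>0$. Let $\zeta(x,t)\in[0,1]$ vanish for
$t>s$, and let $M(x,t)$ be symmetric matrices with
\[
 0\le M\le b\zeta I,\qquad \tr M\ge\beta b\zeta .
\]
Suppose that $\zeta$ and $M$ are $\eta t^{-1/2}$-Lipschitz in $x$. Let $\xi$ be
a Lipschitz field such that, with $z=x-y$,
\[
 (\xi(x)-\xi(y))\cdot z\ge M(x,t)z\cdot z-\eta|z|^2\big(1+|z|t^{-1/2}\big)
 \quad\text{for all }x,y\in\R^n,\ t>0.
\]
Then
\[
 Q(\xi)\ge b\int\chi U\int_0^\infty\zeta\Big(\partial_t(tU_t)+\frac{\beta-2}2U_t\Big)\dd t\dd x
 -C\eta E_*-C\sqrt s\,\Lambda_* .
\]
\end{lemma}

\begin{proof}
We have $-\frac12\nabla\Gamma(z)=\int_0^\infty\frac z{4t}G_t(z)\dd t$. Since
$t^{-1}|z|^2(1+|z|t^{-1/2})G_t\le CG_{2t}$, the error term in the hypothesis
contributes at most $C\eta E_*$. With $T=\chi(b\zeta I-M)\ge0$, the main term
satisfies
\[
 \chi\frac{Mz\cdot z}{4t}G_t
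 =\chi\Big(tM:D^2G_t+\frac{\tr M}2G_t\Big)
 =\chi\Big(b\zeta\,t\partial_tG_t+\frac{\tr M}2G_t\Big)-tT:D^2G_t ,
\]
where all coefficients are evaluated at $(x,t)$. The first term on the right
gives at least the stated integral.

In the second term, symmetry allows us to replace $T(x)$ by
$\frac12(T(x)+T(y))$. For $R=T^{1/2}$,
\[
 T(x)+T(y)=R(x)R(y)+R(y)R(x)+(R(x)-R(y))^2 .
\]
Let $f_l$ be the $l$-th column of $UR$. The products give a nonnegative
contribution, because
\[
 -\iint R(x)R(y):D^2G_t(x-y)\,U(x)U(y)=\sum_l\|\dv(G_{t/2}*f_l)\|_2^2 .
\]
Operator monotonicity of the square root gives
\[
 |R(x)-R(y)|^2\le|T(x)-T(y)|\le C(\eta t^{-1/2}+\Lip\chi)|z| .
\]
Since $t|z||D^2G_t|\le C\sqrt t\,G_{2t}$ and $T=0$ for $t>s$, the square
contributes at most $C(\eta+\sqrt s\Lip\chi)E_*$ in absolute value.
\end{proof}

We shall truncate eigenvalues by the map $S\mapsto\min\{S,b\}$, which is
Lipschitz on symmetric matrices. We also use the centered maximal function
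$U^*\ge U_t$. The weak-type bound
$|\{U^*>h\}|\le Ch^{-1}\int_{\{U>h/2\}}U$ gives
$\int_{\{U^*>1\}}U^*\le C(1+H_*)$. From $\ln y\le\sqrt y$ and the
Cauchy--Schwarz inequality, we get
\begin{equation}\label{max}
 \int\chi U\ln_+U^*\le\int\chi U\ln_+U+\int_{\{U^*>1\}}\sqrt{UU^*}
 \le\int\chi U\ln_+U+C(1+H_*)^{1/2}.
\end{equation}

\begin{proof}[Proof of \eqref{euc1}]
Fix $\eta\in(0,\frac12)$. Call $B(x,r)$ \emph{heavy} if
$\int_{B(x,r)}U\ge\eta r^{n-2}$, and let $O$ be the union of the balls
$B(x,\eta^{-3}r)$ over all heavy balls. By Vitali's lemma, $O$ is covered by
balls $B(x_i,5\eta^{-3}r_i)$ for which the heavy balls $B(x_i,r_i)$ are
disjoint. Hence $\sum r_i^{n-2}\le1/\eta$. Thus $O$ is bounded, its
projections satisfy the hypothesis of Lemma~\ref{l:three} with $R\le C_\eta$,
and $d\le C_\eta$. Set
\[
 \zeta(x,t)=\min\Big\{1,\Big(\frac{\eta^2d(x)}{\sqrt t}-1\Big)_+\Big\}.
\]
If $O\neq\emptyset$, take $\xi,S,b$ from Lemma~\ref{l:three} and put
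$M=\zeta\min\{S,b\}$, extended by zero. Where $\zeta>0$ we have
$1/(\eta d)\le\eta t^{-1/2}$. Hence Lemma~\ref{l:stress} applies with $\beta=3$,
with $C\eta$ in place of $\eta$, and with $s\le C_\eta$. Since $\zeta$ is
nonincreasing in $t$, we have $\int_0^\infty\zeta\,\partial_t(tU_t)\dd t\ge0$.
Together with \eqref{V}, this yields
\begin{equation}\label{fine}
 \int\chi U\int_0^\infty\zeta U_t\dd t\dd x\le C+C\eta E_*+C_\eta\Lambda_* .
\end{equation}
This is also true if $O=\emptyset$, since then $\zeta=0$.

If $\zeta(x,t)<1$, then $\sqrt t>\eta^2d(x)/2$. A heavy ball $B(x,r)$ has
$r\le\eta^3d(x)$, so no ball $B(x,r)$ with $r\ge\sqrt t$ is heavy. Summing over
dyadic annuli gives $tU_t(x)\le C\eta$. Consequently,
\[
 \int_0^\infty(1-\zeta)U_t\dd t
 \le C\int_0^\infty\min\{\eta,\,tU^*,\,t^{1-n/2}\}\frac{\dd t}t
 \le C+C\eta\ln_+U^* .
\]
Integrate this against $\chi U$, add \eqref{fine}, use \eqref{max}, and choose
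$\eta$ small in terms of $\kappa$.
\end{proof}

For \eqref{euc2} we estimate the interaction at a single scale,
\[
 K(s)=\int\chi U\,sU_s,\qquad\text{for which}\qquad
 \int\chi UP=\int_\R K(e^{-j})\dd j .
\]

\begin{lemma}\label{l:scale}
After enlarging $\rho_*$, for all $s>0$, $\rho\ge\rho_*$ and
$\eps\in(0,\frac12]$, with $B=\rho^{\eps^{-\gamma}}$,
\begin{equation}\label{key}
 (1-\eps)K(s)\le(2+\sigma)\int_{\{sU^*\ge B^{-n-2}\}}\chi U
 +CN\big(\rho^{-1}+B\sqrt s\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $r=\sqrt s$. For a constant $C_0\ge1$ fixed below, consider the bounded set
\[
 X=\Big\{x:\int_{B(x,\rho r/2)}U\ge C_0\rho^{-1}r^{n-2}(1+P(x))\Big\}.
\]
We have $sG_s\le Cr^{2-n}$ everywhere, and $sG_s(z)\le C\rho^{-1}\Gamma(z)$ for
$|z|\ge\rho r/2$. Thus $sU_s\le C\rho^{-1}(1+P)$ outside $X$, and this region
contributes at most $CN/\rho$ to $K(s)$. We may assume $X\ne\emptyset$.

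Take a ball of radius $\ell r$ with $\ell\ge\rho$, and a maximal
$\rho r$-separated family $x_1,\dots,x_k$ in its intersection with $X$.
Arrange that $P(x_1)$ is the least of the values $P(x_i)$. The disjoint balls
$B(x_i,\rho r/2)$ lie in $B(x_1,3\ell r)$, whose mass is at most
$C(\ell r)^{n-2}P(x_1)$. So $k\le CC_0^{-1}\rho\ell^{n-2}$. For large $C_0$,
Lemma~\ref{l:two} therefore applies to $X/r$. After scaling back, we have
$\xi$ and $S\in\mathcal K$, vanishing outside $X_{Br}$, with
\[
 |\xi|\le Br,\qquad|D\xi-S|+r|\nabla S|\le C/\rho,\qquad
 \tr S\ge2-\eps\ \text{ on }X_{\rho r}.
\]
In particular, $\xi$ is $C/\rho$-monotone.

On $X_{\rho r}$ we have $\tr\min\{S,1-\eps\}\ge2(1-\eps)$. This is clear if two
eigenvalues exceed $1-\eps$; otherwise the truncation lowers the trace by at
most $\eps$. Hence Lemma~\ref{l:stress} applies with $b=1-\eps$, $\beta=2$,
$\eta=C/\rho$ and
\[
 \zeta=\Big(1-\frac{\dist(x,X)}{\rho r}\Big)_+\mathbf1_{\{t\le s\}},\qquad
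 M=\zeta\min\{S,1-\eps\}.
\]
Combining it with \eqref{V} gives
\[
 (1-\eps)\int_X\chi U\,sU_s\le(2+\sigma)\int_{X_{Br}}\chi U+CN(\rho^{-1}+Br).
\]
Finally, for $x\in X_{Br}$ the ball $B(x,2Br)$ has mass at least
$\rho^{-1}r^{n-2}$. Thus $sU^*(x)\ge c\rho^{-1}B^{-n}\ge B^{-n-2}$.
\end{proof}

\begin{proof}[Proof of \eqref{euc2}]
Since $\int\chi UP\le N$, we may assume that $N$ is large. Fix $a>0$ with
$(2^{\gamma+1}+2)a\le1/(2(n-2))$. Write $s=e^{-j}$ and $j_1=(\ln N)/(n-2)$.

For $j\le j_1$ we use $K(s)\le Cs^{1-n/2}$. This range contributes at most
$CN^{1/2}$.

For $j_1\le j\le N^a$ we use \eqref{key} with $\eps=\frac12$ and $\rho=N^{2a}$.
Then $B\sqrt s\le N^{-2a}$, so $K(s)\le CN^{1-2a}$. This range contributes at
most $CN^{1-a}$.

For $j\ge N^a$ we choose $\eps=j^{-1/(2\gamma)}$ and $\rho=Nj^2\le j^{2+1/a}$.
Then $\ln B=\sqrt j\ln\rho$. As $N$ is large,
\[
 (n+2)\ln B\le j^{3/4},\qquad N(\rho^{-1}+B\sqrt s)\le2j^{-2}.
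\]
On the domain of integration in \eqref{key} we thus have
$\ln U^*\ge j-j^{3/4}\ge(1-N^{-a/4})j$. With $a'=\min\{a/4,a/(2\gamma)\}$,
Fubini's theorem gives
\[
 \int_{N^a}^\infty K(e^{-j})\dd j\le(2+\sigma)(1+CN^{-a'})\int\chi U\ln_+U^*+C .
\]
Now \eqref{max} and $H_*\le N$ prove \eqref{euc2} with $\theta_0=1-a'$.
\end{proof}

\subsection{Passage to bounded domains}

Constants may now depend on $\Omega$. We use the classical bounds for the
Neumann Green function $\cG$ of $A$,
\begin{equation}\label{green}
 C^{-1}|x-y|^{2-n}\le\cG(x,y)\le C|x-y|^{2-n},\qquad
 |\nabla_x\cG(x,y)|\le C|x-y|^{1-n}.
\end{equation}
Fix finitely many maps $\Psi:B_{3R}\to\bar\Omega$ such that the sets
$\Psi(B_R)$ cover $\bar\Omega$. Each is either a translation onto an interior
ball or a doubled system of normal coordinates,
\[
 \Psi(x',x_n)=p(x')-|x_n|\,\nu(p(x')),
\]
where $p$ parametrizes part of $\partial\Omega$. In the second case,
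$g=D\Psi^TD\Psi$ has the block form $\operatorname{diag}(g'(x',|x_n|),1)$. So in
both cases $g$ is Lipschitz on $B_{3R}$. Put $J=\sqrt{\det g}$ and
$\Gamma_y(z)=\Gamma(g(y)^{1/2}z)$. For $w,V$ as in Proposition~\ref{p:EH}, set
\[
 U=(w\circ\Psi)\mathbf1_{B_{2R}},\qquad \tilde V=V\circ\Psi,\qquad P=\Gamma*U .
\]
By \eqref{green}, $P\le C\tilde V$ on $B_{2R}$. Hence $\int UP\le CE$.

\begin{lemma}\label{l:par}
For almost every $x\in B_R$,
\begin{gather}
 \tilde V(x)\le\int\big(J(y)\Gamma_y(x-y)+C|x-y|^{5/2-n}\big)U(y)\dd y+C\delta,\label{par1}\\
 \Big|\nabla\tilde V(x)-J(x)\int(\nabla\Gamma_x)(x-y)U(y)\dd y\Big|\le C\tilde V(x).\label{par2}
\end{gather}
\end{lemma}

\begin{proof}
We treat a boundary chart; in an interior chart one omits the reflected term.
By evenness we may assume $x_n>0$. Let $y\in B_{2R}$ with $y_n>0$, let
$\bar y=(y',-y_n)$, and let $\vartheta\in C_c^\infty(B_{3R})$ be radial and equal
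to $1$ on $B_{5R/2}$. The function
\[
 k(x)=\vartheta(x)\big(\Gamma_y(x-y)+\Gamma_y(x-\bar y)\big)
\]
is even in $x_n$. Regarded as a function on $\Omega$, it satisfies the Neumann
condition. Since $|g(x)-g(y)|\le C|x-y|\le C|x-\bar y|$, it also satisfies
$Ak=\delta_{\Psi(y)}+f$ with $|f|\le C|\cdot-\Psi(y)|^{1-n}$. Therefore
$\cG(\cdot,\Psi(y))-k=-A^{-1}f$. By \eqref{green} and $n\ge3$, this difference is
$O(|x-y|^{5/2-n})$ and its gradient is $O(|x-y|^{2-n})$.

Integrate against $w$ over $\Psi(B_{2R})$; the reflected term becomes the
integral over the lower half-ball. Sources outside $\Psi(B_{2R})$ contribute
$O(\int w)$ to $\tilde V$ and to its gradient, and
$\int w\le\min\{\delta,C\tilde V\}$. Replacing $J(y)\nabla\Gamma_y$ by
$J(x)\nabla\Gamma_x$ changes the kernel by $O(|x-y|^{2-n})$. All errors in the
gradient are thus bounded by $CP+C\tilde V\le C\tilde V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:EH}]
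Let $\sigma_1=\sigma_1(\Omega)$ be small and $\sigma\in(0,\sigma_1]$. Take a
partition of unity $\{\chi_\alpha\}$ on $\bar\Omega$ with at most $C\sigma^{-n}$
members, with supports of diameter at most $\sigma$, and with
$\Lip\chi_\alpha\le C/\sigma$. Fix $\alpha$ and a chart such that
$\chi=\chi_\alpha\circ\Psi$ has compact support in $B_R$. After a linear change of
the variables $x'$, with uniformly bounded distortion, we have $g=I+O(\sigma)$
within distance $\sigma$ of that support.

\emph{The virial hypothesis.} We can write
\[
 J(x)g(x)^{-1}\nabla\Gamma_x(z)=h(x,z)\nabla\Gamma(z),\qquad
 h(x,z)=J(x)\frac{|z|^n}{|g(x)^{1/2}z|^n}.
\]
Here $h$ is even in $z$, Lipschitz in $x$ uniformly in $z$, and equal to
$1+O(\sigma)$ on the support of $\chi$. By \eqref{par2},
\[
 g^{-1}\nabla U-U\int h(x,x-y)\nabla\Gamma(x-y)U(y)\dd y
\]
has $L^1(B_R)$ norm at most $C(\Lambda/\ell+E)$. Multiply by $\chi\xi$, where $\xi$
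is bounded, Lipschitz and $\eta$-monotone, and integrate the first term by parts.
Symmetrize the double integral. Replacing $\chi(y)h(y,z)$ by $\chi(x)h(x,z)$
costs $C\sigma^{-1}E\|\xi\|_\infty$. We obtain
\begin{multline*}
 -\frac12\iint\chi(x)h(x,x-y)(\xi(x)-\xi(y))\cdot\nabla\Gamma(x-y)\,U(x)U(y)\\
 \le\int\chi U(\dv\xi+C\sigma|D\xi|)+C\Big(\frac\Lambda\ell+\frac{E+\delta}\sigma\Big)\|\xi\|_\infty .
\end{multline*}
Since $-(\xi(x)-\xi(y))\cdot\nabla\Gamma(x-y)\ge-C\eta\Gamma(x-y)$, the left side is
at least $(1-C\sigma)Q(\xi)-C\eta E$.

Let $\ell_1=C\ell$ be such that $\ell_1^{2-n}\int U\le1$. Replace $U$, $\chi$, $\xi$
by $\ell_1^2U(\ell_1\cdot)$, $\chi(\ell_1\cdot)$, $\ell_1^{-1}\xi(\ell_1\cdot)$. This
multiplies $Q$, $\int U$ and $\int UP$ by $\ell_1^{2-n}\simeq\delta^{-1}$. The rescaled
density satisfies the hypotheses of Section~\ref{s:eucl}, with $C\sigma$ in
place of $\sigma$ and
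\begin{equation}\label{stars}
 E_*=\frac{CE}\delta,\qquad
 \Lambda_*=\frac C\delta\Big(\Lambda+\frac\ell\sigma(E+\delta)\Big),\qquad
 H_*\le\frac{C(H+\delta)}\delta .
\end{equation}

\emph{Summation.} Let $k=1$ for an interior chart and $k=2$ for a boundary
chart. Splitting \eqref{par1} at $|x-y|=\sigma$ gives the first of the estimates
\begin{align*}
 k\int_\Omega\chi_\alpha wV&\le(1+C\sqrt\sigma)\int\chi UP+C\sigma^{2-n}\delta^2,\\
 \int\chi U\ln_+(\ell_1^2U)&\le(1+C\sigma)k\int_\Omega\chi_\alpha w\ln_+(\ell^2w)+C\delta,
\end{align*}
and the second follows from $J=1+O(\sigma)$.
With $\sigma=\sigma_1$, we sum \eqref{euc1} over $\alpha$ and use \eqref{stars}:
\[
 E\le C\kappa(E+H)+C_\kappa(\delta+\Lambda+\ell E).
\]
Choosing first $\kappa$ and then $\delta_0$ small proves \eqref{EH1}.

Next put $N_1=1+(E+H+\Lambda)/\delta$, so that $N\le CN_1/\sigma$. Summing
\eqref{euc2} gives
\[
 E\le(2+C\sqrt\sigma)H+C\sigma^{-2n}\delta N_1^{\theta_0}.
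\]
The choice $\sigma=\sigma_1N_1^{-(1-\theta_0)/(4n)}$ yields
$E\le2H+C\delta N_1^\theta$ with $\theta=1-(1-\theta_0)/(8n)$. If $E\le2H$, then
\eqref{EH2} is trivial. Otherwise \eqref{EH1} gives $H\le E\le C(\delta+\Lambda)$,
so that $N_1\le C(1+\Lambda/\delta)$. This proves \eqref{EH2}.
\end{proof}

Below we write $H^1=W^{1,2}(\Omega)$. We use twice that
$\|V\|_{H^1}^2=E$ and that, for $h=A^{-1}f$,
\begin{equation}\label{pair}
 \int_\Omega w|\nabla h|=\langle V,|\nabla h|\rangle_{H^1}
 \le C\sqrt E\,\|h\|_{W^{2,2}}\le C\sqrt E\,\|f\|_2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:FD}]
Take $w=u$ and $\delta=\delta_0$. Completing the square in $v$ gives
$\cF\ge H-E/2-|\Omega|/e$. We may therefore assume $E>2H$. With
$h=v-V=-A^{-1}(\Delta v-v+u)$ we have
\[
 \nabla u-u\nabla V=u\nabla(\ln u-v)+u\nabla h,
\]
so $\Lambda\le C\sqrt{(1+E)\cD}$ by \eqref{pair}. From \eqref{EH1} we get
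$E\le C(1+\Lambda)$, and hence $\Lambda\le C(1+\cD)$. Now apply \eqref{EH2}.
\end{proof}

\section{Relative energy estimates and blow-up}\label{s:dyn}

We work under the hypotheses of Theorem~\ref{t:conc}. Constants depend on
$\Omega$, $\tau$ and $L$, but not on $K$, which is taken large. By local
Schauder theory, there is $t_0=t_0(\Omega,\tau,L)>0$ such that the solution
$(\bar u,\bar v)$ with data $(\bar u_0,\bar v_0)$ is bounded in
$C^{2,1}(\bar\Omega\times[0,t_0])$ and satisfies $\bar u\ge1/(2L)$. Let $(u,v)$
be a second solution, and put
\[
 a=u-\bar u,\qquad b=v-\bar v,\qquad \bar\mu=\ln\bar u-\bar v,\qquad
 \psi=\ln(u/\bar u)-b .
\]
Then $\ln u-v=\psi+\bar\mu$ and $\tau b_t=a-Ab$. The relative energy and
dissipation are
\[
 W=\int_\Omega\Big(u\ln\frac u{\bar u}-u+\bar u\Big)-\int_\Omega ab+\frac12\|b\|_{H^1}^2,
 \qquad D=\int_\Omega u|\nabla\psi|^2+\tau\int_\Omega b_t^2 .
\]
All statements below concern times $0<t<\min\{t_0,T_{\max}\}$.

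\subsection{Stability and the relative energy}

The first lemma shows that $u-\bar u$ carries little mass at high density,
however large that density becomes. Put $\Phi(s)=\min\{s^2,|s|\}$.

\begin{lemma}\label{l:stab}
It holds that
$\int_\Omega(\Phi(a)+\Phi(b))\le C(\|a(0)\|_1+\|b(0)\|_1)$.
\end{lemma}

\begin{proof}
Denote the left side by $Z$. The sum $c=a+b$ satisfies
\[
 c_t=\Delta c-\dv j+\tau^{-1}(a-b),\qquad
 j=u\nabla b+a\nabla\bar v+(1-\tau^{-1})\nabla b,
\]
with zero boundary flux. Let $\beta_1$ be even, with $\beta_1(0)=0$ and
$\beta_1''(s)=(1-|s|)_+$, and let $\beta_2(s)=\sqrt{1+s^2}-1$. Both are
comparable to $\Phi$, and $|\beta_i'(s)|\le\min\{1,|s|\}$. We also have
$\min\{1,|r|\}|s|\le C(\Phi(r)+\Phi(s))$.

Since $u,v\ge0$, the functions $a$ and $b$ are bounded below. Therefore
$|a|,|b|\le C$ on $\{|c|\le1\}$, and there
$|j|^2\le C\beta_2''(b)|\nabla b|^2+C\Phi(a)$. It follows that
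\begin{align*}
 \frac{\mathrm d}{\mathrm dt}\int_\Omega\beta_1(c)
 &\le\frac14\int_\Omega\beta_1''(c)|j|^2+CZ\le C\int_\Omega\beta_2''(b)|\nabla b|^2+CZ,\\
 \tau\frac{\mathrm d}{\mathrm dt}\int_\Omega\beta_2(b)&\le-\int_\Omega\beta_2''(b)|\nabla b|^2+CZ .
\end{align*}
Add a large multiple of the second inequality to the first. The resulting
functional is comparable to $Z$, and Gronwall's lemma applies.
\end{proof}

\begin{lemma}\label{l:rel}
It holds that $W'\le-D/2+C\|b\|_{H^1}^2$.
\end{lemma}

\begin{proof}
Direct differentiation gives
\[
 W'=\int_\Omega u_t\psi+\int_\Omega\bar u_t\Big(b-\frac u{\bar u}+1\Big)-\tau\int_\Omega b_t^2 .
\]
Insert $u_t=\dv(u\nabla(\psi+\bar\mu))$ and $\bar u_t=\dv(\bar u\nabla\bar\mu)$, and
use $u\nabla\psi=\bar u\nabla(u/\bar u)-u\nabla b$. This gives
$W'=-D+\int_\Omega a\nabla\bar\mu\cdot\nabla b$. Now $a=\tau b_t-\Delta b+b$. Since
$\partial_\nu b=\partial_\nu\bar\mu=0$,
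\[
 -\int_\Omega\Delta b\,\nabla\bar\mu\cdot\nabla b
 =\int_\Omega\Big(D^2\bar\mu\,\nabla b\cdot\nabla b-\frac12\Delta\bar\mu\,|\nabla b|^2\Big).
\]
Young's inequality handles the other two terms.
\end{proof}

From now on the data of $(u,v)$ satisfy
\begin{equation}\label{data}
 \|a(0)\|_1+\|b(0)\|_1\le2\delta,\qquad \|b(0)\|_{H^1}^2\le\delta,\qquad
 \int_{B(x_0,\lambda)}u_0\ge\frac\delta2 .
\end{equation}
By Lemma~\ref{l:stab}, $\int_\Omega(\Phi(a)+\Phi(b))\le C_1\delta$ for some
$C_1\ge1$. Put
\[
 k=1+\sup\bar u,\qquad w=(u-k)_+,\qquad \ell=(C_1\delta)^{1/(n-2)} .
\]
Then $|\{u>k\}|\le C_1\delta$ and $\int_\Omega w\le C_1\delta$. In particular, $u$ has
mass at most $C\delta$ on any set of measure at most $C\delta$. For large $K$,
Proposition~\ref{p:EH} applies to $w$ with $C_1\delta$ in place of $\delta$. Let
$V,E,H,\Lambda$ be the quantities defined there.

Confining a mass $\delta$ to the scale $\ell$ has an entropy cost of order
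$\delta\ln(1/\ell)$. We keep track of it through
\[
 I(t)=\int_\Omega uf,\qquad
 f(x)=\Big(2\ln\frac1\ell-(n+1)\ln\Big(1+\frac{|x-x_0|}\ell\Big)\Big)_+ .
\]
This function satisfies
\begin{equation}\label{f}
 e^{-f}\ge\ell^2,\qquad|\nabla f|\le C/\ell,\qquad
 |\{f>0\}|\le\int_{\{f>0\}}e^f\le C\ell^{n-2}\le C\delta .
\end{equation}
The next lemma is the relative form of \eqref{Wink}.

\begin{lemma}\label{l:static}
The quantity $R=H-E/2$ satisfies
\begin{equation}\label{RW}
 R\le W-I+C\delta\qquad\text{and}\qquad -R\le C\delta(1+\ell^2D/\delta)^\theta .
\end{equation}
Moreover, if $K$ is large,
\begin{equation}\label{Wprime}
 W'\le-D/4+C(W_++\delta).
\end{equation}
\end{lemma}

\begin{proof}
Write $a=w+a_1$ with $a_1=\min\{u,k\}-\bar u$. Then $|a_1|\le C$ and
$\|a_1\|_2^2\le C\delta$. Hence $b_1=A^{-1}a_1$ satisfies $\|b_1\|_{C^1}\le C$ and
$\|b_1\|_{H^1}^2\le C\delta$, and
\[
 b=V+b_1+h,\qquad h=-\tau A^{-1}b_t .
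\]
Completing the square gives
\[
 -\int_\Omega ab+\frac12\|b\|_{H^1}^2\ge-\frac12\int_\Omega aA^{-1}a\ge-\frac E2-C\delta .
\]
The entropy integrand in $W$ is nonnegative. On $\Sigma=\{u>k\}\cup\{f>0\}$ it
is at least
\[
 u\ln u-Cu=uf+u\ln(ue^{-f})-Cu\ge uf+u\ln_+(\ell^2u)-e^f-Cu .
\]
Since $\int_\Sigma(e^f+u)\le C\delta$, the first estimate in \eqref{RW} follows.

Next, almost everywhere,
\[
 \nabla w-w\nabla V=\mathbf1_{\{u>k\}}\big(u\nabla\psi+u\nabla\ln\bar u+k\nabla b\big)
 +w\nabla(b_1+h).
\]
We use the Cauchy--Schwarz inequality, \eqref{pair}, and
$\|b\|_{H^1}\le C\sqrt{E+\delta+D}$. This gives
\begin{equation}\label{Lam}
 \Lambda\le C\ell\sqrt{\delta+E}\,\sqrt{\delta+D}\le C\sqrt{\delta+E}\,\sqrt{\delta+\ell^2D}.
\end{equation}
By \eqref{EH1}, $E/2\le R+C(\delta+\Lambda)$. Hence Young's inequality yields
\begin{equation}\label{Eb}
 E\le4R_++C(\delta+\ell^2D).
\end{equation}
If $R\le0$, then \eqref{Lam} and \eqref{Eb} give $\Lambda\le C(\delta+\ell^2D)$, and
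\eqref{EH2} proves the second estimate in \eqref{RW}. If $R>0$, that estimate is
trivial.

Finally, split $|b|=\min\{|b|,1\}+(|b|-1)_+$. Ehrling's lemma and
$\int_\Omega\Phi(b)\le C\delta$ give $\|b\|_2\le\eps\|b\|_{H^1}+C_\eps\sqrt\delta$ for
every $\eps>0$. From
$\|b\|_{H^1}^2=\langle V+b_1,b\rangle_{H^1}-\tau\int_\Omega b_tb$ we deduce, after
renaming $\eps$,
\[
 \|b\|_{H^1}^2\le CE+\eps D+C_\eps\delta .
\]
Insert this and \eqref{Eb} into Lemma~\ref{l:rel}, and use $R_+\le W_++C\delta$.
For small $\eps$ and $\ell$ we obtain \eqref{Wprime}.
\end{proof}

\subsection{The blow-up criterion and its consequences}

A solution that survives until time $2\ell^2$ can dissipate only a limited
amount of relative energy. A concentrated mass must dissipate more than that.

\begin{proof}[Proof of Theorem~\ref{t:conc}]
Put $\Theta=\delta\lambda^{2-n}\ge K$ and $M=\ln\Theta\ge1$. Note that
$\lambda\le\ell$, and that $2\ell^2<t_0$ if $K$ is large.

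\emph{The initial data.} For $u_0=\bar u_0+q$, the entropy part of $W(0)$ is at
most
\[
 \int_{B(x_0,\lambda)}(L+q)\ln(C\delta\lambda^{-n})
 \le\delta\ln(\delta\lambda^{-n})+C\delta\le2\delta\ln\frac1\ell+CM\delta .
\]
Here we used $\delta\lambda^{-n}=\delta^{-2/(n-2)}\Theta^{n/(n-2)}$. Also
$I(0)\ge2\delta\ln(1/\ell)-C\delta$. The entropy and $I(0)$ depend continuously on
$u_0\ge0$ in $L^p$, and $-ab\le\bar v|a|+\bar u|b|$ for any nonnegative data.
Thus all data in a sufficiently small $L^p\times W^{1,2}$ neighborhood of
$(\bar u_0+q,\bar v_0)$ satisfy \eqref{data} and
\begin{equation}\label{W0}
 W(0)-I(0)\le CM\delta,\qquad W(0)\le C\delta\Big(M+\ln\frac1\ell\Big).
\end{equation}
We use nothing else about the data. Suppose that $T_{\max}>2\ell^2$.

\emph{An upper bound for the dissipation.} Set
$Y(t)=\delta^{-1}\int_0^tD$ for $t\le2\ell^2$. By \eqref{Wprime}, \eqref{W0} and
Gronwall's lemma, $W_+\le C\delta(M+\ln(1/\ell))$. Integrating \eqref{Wprime} once
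more, we see that $Y$ is finite and
\[
 W(t)\le W(0)-\tfrac14\delta Y(t)+CM\delta .
\]
By \eqref{f},
$|I'|=|\int_\Omega u\nabla(\psi+\bar\mu)\cdot\nabla f|\le C\ell^{-1}(\sqrt{\delta D}+\delta)$.
Therefore $I(t)\ge I(0)-C\delta(1+\sqrt{Y(t)})$. Combining these bounds with
\eqref{W0} and the first estimate in \eqref{RW} gives
$R\le\delta(CM-Y/8)$. The second estimate in \eqref{RW} now yields the closed
inequality
\begin{equation}\label{ode}
 Y\le CM+C(1+\ell^2Y')^\theta\quad\text{on }(0,2\ell^2].
\end{equation}
If $Y(\ell^2)$ exceeds a large multiple of $M$, then $\ell^2Y'\ge cY^{1/\theta}$ on
$[\ell^2,2\ell^2]$. Integration gives $Y(\ell^2)^{1-1/\theta}\ge c(1/\theta-1)$, so
$Y(\ell^2)\le C$. In every case,
\begin{equation}\label{diss}
 \int_0^{\ell^2}D\le CM\delta .
\end{equation}

\emph{The contradiction.} Choose $\phi\in C_c^\infty(B(x_0,2\lambda))$ with
$0\le\phi\le1$, $\phi=1$ on $B(x_0,\lambda)$, and
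$\lambda|\nabla\phi|+\lambda^2|D^2\phi|\le C$. The mass of $u$ in $B(x_0,2\lambda)$ is at
most $C\delta$. Hence $y=\int_\Omega u\phi^2$ satisfies $y(0)\ge\delta/2$ and
\[
 |y'|\le C\lambda^{-1}\sqrt y\,\big(\sqrt D+\sqrt\delta\big).
\]
By \eqref{diss}, there is a small $c>0$ such that $y\ge\delta/4$ up to the time
$t_1=c\lambda^2/M\le\ell^2$. As $\lambda^n\le\delta/K$, we get
$\int_\Omega a\phi^2\ge\delta/8$ on $(0,t_1)$.

On the same interval, \eqref{diss} gives
$\|b(t)-b(0)\|_2\le C\sqrt{t_1M\delta}\le C\lambda\sqrt\delta$. Test
$a=\tau b_t+Ab$ with $\phi^2$ and use \eqref{data}:
\begin{align*}
 \frac\delta8&\le\tau\int_\Omega b_t\phi^2+\int_\Omega(b-b(0))A(\phi^2)
 +\langle b(0),\phi^2\rangle_{H^1}\\
 &\le C\lambda^{n/2}\sqrt D+C\lambda^{n/2-1}\sqrt\delta .
\end{align*}
Average over $(0,t_1)$ and apply \eqref{diss} again. This gives
$\delta\le CM\lambda^{n/2-1}\sqrt\delta$, that is, $\sqrt\Theta\le C\ln\Theta$. For
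large $K$ this is false. Therefore $T_{\max}\le2\ell^2\le K\delta^{2/(n-2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gen}]
Smoothing by the Neumann heat semigroup shows that the pairs of mass $m$ in
$\bigcup_L\mathcal R(L)$ are dense in $\mathcal I(m)$ for $L^p\times W^{1,2}$. In
case (ii) we smooth only $u_0$. Fix such a pair $(u_*,v_*)$, a point
$x_0\in\Omega$, and a nonnegative $\phi\in C_c^\infty(B_1)$ with $\int\phi=1$. Choose
$L\ge\|\phi\|_\infty$ so that $(su_*,v_*)\in\mathcal R(L)$ for all $s\in[\frac12,1]$.
Let $K$ be given by Theorem~\ref{t:conc}, and for small $\lambda$ put
\[
 \delta=K\lambda^{n-2},\qquad
 u_{0,\lambda}=\Big(1-\frac\delta m\Big)u_*+\delta\lambda^{-n}\phi\Big(\frac{x-x_0}\lambda\Big).
\]
Then $(u_{0,\lambda},v_*)\in\mathcal I(m)$ and
$\|u_{0,\lambda}-u_*\|_p\le C\lambda^{n/p-2}\to0$ as $\lambda\to0$. By
Theorem~\ref{t:conc}, $T_{\max}\le C\lambda^2\le T$ throughout a neighborhood of
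$(u_{0,\lambda},v_*)$. The union of these neighborhoods is open and dense, which
proves (i) and (ii).

For (iii), let $C$ be the constant in Proposition~\ref{p:FD}. If $y=-\cF$
satisfies $y(0)\ge2C$, then $y'=\cD\ge(y/(2C))^{1/\theta}$ on $(0,T_{\max})$.
Integration gives the stated bound, after enlarging $C$.
\end{proof}

\appendix

\section{The optimal exponent for radial pairs}\label{s:rad}

\begin{proposition}
Let $\Omega=B_R\subset\R^n$ with $n\ge3$, and let $m>0$. There is
$C=C(n,m,R,\tau)$ such that
\[
 -\cF(u,v)\le C\big(1+\cD(u,v)^{(n-2)/n}\big)
\]
for all positive radial $u\in C^1(\bar\Omega)$ and $v\in C^2(\bar\Omega)$ with
$\int_\Omega u=m$ and $\partial_\nu v=0$. No smaller exponent is possible.
\end{proposition}

\begin{proof}
We follow the local mass argument of \cite{MW,MLL}. Let $E=\int_\Omega uA^{-1}u$,
so that $-\cF\le E/2+|\Omega|/e$. Put $M(r)=\int_{B_r}u$ and
\[
 X(r)=\int_0^rs^{2-n}MM'\dd s=\frac{M(r)^2}{2r^{n-2}}+\frac{n-2}2\int_0^r\frac{M^2}{s^{n-1}}\dd s .
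\]
By \eqref{green} and Newton's theorem, $E\le C(X(r)+r^{2-n})$ for $0<r\le R$.

Write $Av=u+f$ and $u_r=uv_r+\sqrt u\,g$. Then $\|f\|_2^2+\|g\|_2^2\le C\cD$, and
$k:=\|v-f\|_2\le C\sqrt{E+\cD}$. Radial integration gives
$-|\mathbb S^{n-1}|s^{n-1}v_r\ge M(s)-Cks^{n/2}$. Since
$\int_{B_r}\dv(xu)\ge0$, it follows that
\[
 X(r)\le C+Cr\sqrt{\cD}+Ck\int_0^rs^{2-n/2}M'\dd s .
\]
After an integration by parts, the Cauchy--Schwarz inequality bounds the last
integral by $Cr\sqrt{X(r)}$. Hence $X(r)\le C(1+r^2\cD+r^2E)$, and so
\[
 E\le C(1+r^{2-n}+r^2\cD)+Cr^2E .
\]
The choice $r=c(1+\cD)^{-1/n}$ with small $c$ proves the inequality.

For optimality, take radial functions $\phi\in C_c^\infty(B_1)$ and
$\psi\in C_c^\infty(B_2)$ with $\int\phi^2=1$, $\psi\ge0$, and $\psi=1$ on $B_1$. For
small $\lambda$ define
\[
 u=\frac m2\lambda^{-n}\phi^2(x/\lambda)+\frac m{2|\Omega|},\qquad
 v=1+c\lambda^{2-n}\psi(x/\lambda).
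\]
Then $\cF\le C\ln(1/\lambda)-(cm/2-Cc^2)\lambda^{2-n}$, so
$-\cF\ge c'\lambda^{2-n}$ for a small fixed $c$. As $\nabla v$ vanishes on the
concentrated part of $u$,
\[
 \int_\Omega\frac{|\nabla u|^2}u\le C\lambda^{-2},\qquad
 \int_\Omega u|\nabla v|^2\le C\lambda^{2-n},\qquad
 \|\Delta v-v+u\|_2^2\le C\lambda^{-n}.
\]
Thus $\cD\le C\lambda^{-n}$. Letting $\lambda\to0$ excludes every exponent below
$(n-2)/n$.
\end{proof}

\end{document}
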